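\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{\noindent\textsc{Proof: }}
{\hspace{\stretch{1}}$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ind}{{\tt Ind}}

\begin{document}

\title{A sharp local criterion for Tverberg graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph on the vertices of a $(d+1)(q-1)$-simplex is a Tverberg graph if, for every continuous map from the simplex to $\R^d$, there are $q$ disjoint faces that contain no edge of the graph and whose images have a common point. For prime powers $q$, Engstr\"om proved that graphs of maximal degree $D$ with $D(D+1)<q$ are Tverberg graphs, and he conjectured that a linear bound suffices.

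We prove the conjecture with the bound $2D<q$, which is optimal for every $d$ and every prime power $q$. It is even enough that the degrees of any two adjacent vertices add up to less than $q$. The proof applies Morse theory to charged particles on a sphere.

For affine maps and arbitrary $q$, the criterion holds with $q$ replaced by its largest prime power divisor. With $q$ itself, the criterion on degree sums holds for affine maps in all dimensions only if $q$ is a prime power. As an application, the strong chromatic number of a graph is at most $(2+o(1))D$, which is asymptotically optimal.
\end{abstract}

\section{Introduction}

Let $q$ be a prime power and $N=(d+1)(q-1)$. By the topological Tverberg theorem \cite{BSS,O,V}, every continuous map $f$ from the $N$--simplex to $\R^d$ has a \emph{Tverberg partition}: pairwise disjoint faces $F_1,\ldots,F_q$ with $f(F_1)\cap\cdots\cap f(F_q)\neq\emptyset$. A graph $G$ on the vertices of the simplex is a \emph{$(d,q)$--Tverberg graph} if every continuous $f$ has a Tverberg partition in which each $F_i$ is an independent set of $G$. If this is only required of affine maps, we speak of an \emph{affine} $(d,q)$--Tverberg graph.

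Constraints of this type go back to Vu\v ci\'c and \v Zivaljevi\'c \cite{VZ} and to Sch\"oneborn and Ziegler \cite{SZ}. Hell \cite{H} treated disjoint unions of complete graphs, stars, paths and cycles. The first criterion for general graphs is due to Engstr\"om \cite{E}. It requires $q>|N^2(v)|+2|N(v)|$ for all $v$, where $N(v)$ and $N^2(v)$ are the sets of vertices at distance one and two from $v$. In terms of the maximal degree $D$ it gives the condition $D(D+1)<q$, and Engstr\"om conjectured that $D<kq$ is enough for some constant $k>0$ \cite[Conjecture 3.9]{E}.

Engstr\"om and Nor\'en \cite{EN} obtained a linear bound for large $d$ and $D$, at the price of $(1+\varepsilon)$ times as many vertices. Recently M.~Blagojevi\'c and P.~Blagojevi\'c \cite{BB2} proved that $2D<q$ suffices for graphs whose blocks are chordal graphs or cycles. For affine maps they extended this, and also Engstr\"om's criterion, to all $q$, with $q$ replaced in the conditions by its largest prime power divisor $b(q)$. For general graphs the best bound has, as far as we know, remained quadratic.

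Let $\lambda(G)$ be the largest eigenvalue of the signless Laplacian of $G$, the sum of the adjacency matrix and the diagonal matrix of degrees. Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{mainTheorem}}
\emph{Let $q$ be a prime power and $d\geq1$. Every graph $G$ on $(d+1)(q-1)+1$ vertices with $\lambda(G)<q$ is a $(d,q)$--Tverberg graph.}
\medskip

The eigenvalue is controlled by degrees, and this settles the conjecture.

\medskip\noindent
{\bf Corollary \ref{mainCorollary}}
\emph{Let $q$ be a prime power, $d\geq1$, and $G$ a graph on $(d+1)(q-1)+1$ vertices. If $\deg u+\deg v<q$ for every edge $uv$, and in particular if $2D<q$, then $G$ is a $(d,q)$--Tverberg graph.}
\medskip

None of the three inequalities can be relaxed, for any $d$ or $q$, since a graph containing $K_{s,t}$ with $s+t=q$ is never a Tverberg graph (Proposition~\ref{sharp}). The corollary contains Engstr\"om's criterion, because $\deg u\leq |N(v)|+|N^2(v)|$ for $u\in N(v)$. The theorem also contains all of Hell's examples.

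\begin{example}
\emph{Take $d=2$ and $q=16$, so that the simplex has $46$ vertices. The bound $D(D+1)<q$ admits the graphs of maximal degree at most $3$. Corollary~\ref{mainCorollary} admits all graphs of maximal degree at most $7$. Degree $8$ is too much, as $K_{8,8}$ shows.}
\end{example}

For affine maps Tverberg partitions exist for every $q$, so one may hope to drop the prime power hypothesis. We show in Section~\ref{affineSection} that $\lambda(G)<b(q)$ is always sufficient, but that the hope is false.

\medskip\noindent
{\bf Corollary \ref{characterization}}
\emph{An integer $q\geq2$ is a prime power if and only if, for all $d\geq1$, every graph on $(d+1)(q-1)+1$ vertices with $\deg u+\deg v<q$ on all edges is an affine $(d,q)$--Tverberg graph.}
\medskip

In Section~\ref{strongSection} we deduce that the strong chromatic number of a graph is at most $(2+o(1))D$. The conjectured bound is $2D$, and the best previous bound we know of is Haxell's $(11/4+o(1))D$ \cite{Ha2}.

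\begin{remark}
\emph{Particular graphs can do better than the general bound. For prime $q$, Blagojevi\'c, Matschke and Ziegler \cite{BMZ} proved that disjoint unions of complete graphs on at most $q-1$ vertices are Tverberg graphs; by Sober\'on \cite{So} this fails for $q=4$. Their theorem is not contained in ours. Neither are the refinements in \cite{BB2} that allow extra vertices or a few exceptional components.}
\end{remark}

\subsection{Notation}

Graphs are finite and simple, and $[q]=\{1,\ldots,q\}$. A space is $k$--connected if it is non-empty and every map to it from a sphere of dimension at most $k$ is null-homotopic. We identify simplicial complexes with their realizations and describe points by barycentric coordinates. For background we refer to Matou\v sek \cite{M} and Milnor \cite{Mi}.

\section{Independence complex formulation}

The independence complex $\Ind(G\square K_q)$ has the vertex set $V(G)\times[q]$. Its faces are the sets that contain neither two pairs $(v,c),(v,c')$, nor two pairs $(u,c),(v,c)$ with $uv\in E(G)$. In other words, the faces are the partial proper $q$--colorings of $G$. The connection to Tverberg graphs is due to Hell \cite{H}; the formulation below is \cite[Theorem 2.2]{E}.

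\begin{theorem}\label{criterion}
Let $q$ be a prime power, $d\geq1$, and $G$ a graph on $n=(d+1)(q-1)+1$ vertices. If $\Ind(G\square K_q)$ is $(n-2)$--connected, then $G$ is a $(d,q)$--Tverberg graph.
\end{theorem}

For the affine version we also need to restrict the colors of each vertex.

\begin{definition}
Given lists $L(v)\subseteq[q]$, let $X(G,L)$ be the subcomplex of $\Ind(G\square K_q)$ induced on the pairs $(v,c)$ with $c\in L(v)$.
\end{definition}

The eigenvalue enters only through the following standard fact.

\begin{lemma}\label{weights}
Let $s>0$. Then $\lambda(G)<s$ if and only if there are positive numbers $a_v$ with $\sum_{u\in N(v)}(a_u+a_v)<s\,a_v$ for every vertex $v$. If $G$ has an edge, then
\[ \lambda(G)\leq\max_{uv\in E(G)}(\deg u+\deg v)\leq 2D. \]
\end{lemma}

\begin{proof}
The signless Laplacian $Q$ is symmetric and non-negative, and $(Qa)_v=\sum_{u\in N(v)}(a_u+a_v)$. If $\lambda(G)<s$, then $a=\sum_{j\geq0}s^{-j-1}Q^j\mathbf{1}$ is positive and $sa-Qa=\mathbf{1}$. Conversely, if $sa-Qa$ is positive, take its inner product with a non-negative eigenvector for $\lambda(G)$. For the last statement use $a_v=\max(\deg v,1)$.
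\end{proof}

\section{Connectivity of $\Ind(G\square K_q)$ and charged particles}

We regard the colors as fixed points on a sphere and the vertices of $G$ as moving particles. A particle is attracted by the colors in its list and repelled by its neighbors. The attraction is too weak to hold two adjacent particles at one color, so configurations of high potential determine partial proper colorings. We show that at every equilibrium the potential increases in at least $|V(G)|$ independent directions, and Morse theory turns this into connectivity.

The index estimate is modeled on Andreotti and Frankel's proof of the Lefschetz theorem \cite{AF}, and the potential is a smoothed version of the logarithm of the master function of a hyperplane arrangement \cite{Va}. The idea of studying the positively weighted part of an arrangement comes from a conjecture of Mikhalkin and Ziegler, treated by Adiprasito and Bj\"orner \cite{AB}; we use no result from that paper. The threshold $2D$ also appears when spectral methods in the tradition of Garland \cite{G} are applied to colorings, see for example \cite{LO}. Such methods control real homology, which is not enough for Theorem~\ref{criterion}.

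\subsection{The potential}

Fix a graph $G$ with a vertex set $V$ of size $n\geq1$, lists $L(v)\subseteq[q]$, and positive numbers $a_v$ such that
\begin{equation}\label{hyp}
 |L(v)|\,a_v>\sum_{u\in N(v)}a_{uv}\quad\textrm{for all }v\in V,\qquad\textrm{where }a_{uv}=a_u+a_v.
\end{equation}
Define charges $\kappa_{v,c}=(1-\eta)a_v$ for $c\in L(v)$, and $\kappa_{v,c}=-\eta$ for $c\in[q]\setminus L(v)$. By (\ref{hyp}) we can choose $0<\eta<1$ so small that for all $v$ and $c$
\begin{equation}\label{charges}
 \kappa_{v,c}\neq0,\qquad \kappa_{v,c}<a_v,\qquad
 \gamma_v:=\sum_{c'\in[q]}\kappa_{v,c'}-\sum_{u\in N(v)}a_{uv}>0 .
\end{equation}

Identify the colors with $q$ distinct points of the unit sphere $S^2\subset\R^3$. Let $\Sigma$ be the sphere with these points removed, and put $\rho(x)=\prod_c|x-c|$, with Euclidean distances in $\R^3$. Dividing the round metric by $\rho^2$ gives a complete metric on $\Sigma$, and we give $M=\Sigma^V$ the product metric.

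\begin{definition}
For $0<\delta\leq1$ the \emph{potential} is the smooth function on $M$ given by
\[
 \Phi_\delta(x)=\sum_{uv\in E(G)}a_{uv}\log\big(|x_u-x_v|^2+\delta\rho(x_u)\rho(x_v)\big)
 -\sum_{v,c}\kappa_{v,c}\log|x_v-c|^2 .
\]
\end{definition}

We compute in a stereographic coordinate $z\in\C$. Its pole is always chosen away from the colors and from the limit configuration under consideration. We have
\[ |x-x'|^2=\frac{4|z-z'|^2}{(1+|z|^2)(1+|z'|^2)}. \]
Put $r(z)=\rho(x)(1+|z|^2)/2$. This is $\prod_c|z-z_c|$ times a smooth positive function, and the metric on $\Sigma$ is $|dz|^2/r(z)^2$. Up to an additive constant,
\begin{equation}\label{chart}
\begin{split}
 \Phi_\delta={}&\sum_{uv\in E(G)}a_{uv}\log\big(|z_u-z_v|^2+\delta r(z_u)r(z_v)\big)\\
 &-\sum_{v,c}\kappa_{v,c}\log|z_v-z_c|^2+\sum_v\gamma_v\log(1+|z_v|^2).
\end{split}
\end{equation}

\subsection{Connectivity calculations}

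We use Morse theory in the following standard form.

\begin{lemma}\label{morse}
Let $\Phi$ be a smooth function on a complete Riemannian manifold $M$, with $|\nabla\Phi|$ bounded away from zero outside a compact set. Assume that at every critical point the Hessian is positive definite on some subspace of dimension $n$. Then the pair $(M,\{\Phi\geq T\})$ is $(n-1)$--connected for all large $T$.
\end{lemma}

\begin{proof}
A $C^2$--small perturbation with compact support makes all critical points non-degenerate. It preserves the hypotheses \cite[Lemma 22.4]{Mi} and does not change $\{\Phi\geq T\}$ for large $T$. Now $-\Phi$ satisfies the Palais--Smale condition and has finitely many critical points, all of index at least $n$. By \cite{P}, for regular values $T'<T$ the set $\{\Phi\geq T'\}$ is obtained from $\{\Phi\geq T\}$, up to homotopy, by attaching cells whose dimensions are the indices of the critical points in between. Every compact subset of $M$ lies in some $\{\Phi\geq T'\}$, and the claim follows.
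\end{proof}

The next two lemmas verify the hypotheses for the potential.

\begin{lemma}\label{ends}
There are a compact set $K\subset M$ and $\varepsilon>0$ such that $|\nabla\Phi_\delta|\geq\varepsilon$ outside $K$ for all $0<\delta\leq1$.
\end{lemma}

\begin{proof}
Otherwise there are $\delta_k\in(0,1]$ and points $x^k\in M$, converging in $(S^2)^V$ to some $x^0\notin M$, with $|\nabla\Phi_{\delta_k}(x^k)|\to0$. Choose a color $c$ such that $\{v: x^0_v=c\}$ is non-empty, and let $S$ be the vertex set of a component of the subgraph induced on this set. Let $\xi$ be the vector field with components $z_v-z_c$ for $v\in S$ and $0$ for $v\notin S$. Its length at $x^k$ is bounded. We differentiate (\ref{chart}) along $\xi$ at $x^k$, noting that $\xi\log r(z_v)\to1$ for $v\in S$.

For an edge $uv$ inside $S$, the logarithmic derivative of $|z_u-z_v|^2$ is $2$ where it is defined, and that of $\delta_k r(z_u)r(z_v)$ tends to $2$. So the logarithmic derivative of their sum tends to $2$. For an edge with $v\in S$ and $u\notin S$ we have $x^0_u\neq c$. Then $|z_u-z_v|$ stays away from zero, while the derivatives of both summands tend to zero. Finally $\xi\log|z_v-z_c|^2=2$ for $v\in S$, and all remaining terms contribute $o(1)$. Hence
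\[
 \xi\Phi_{\delta_k}(x^k)\longrightarrow 2\Big(\sum_{uv\in E(G),\ u,v\in S}a_{uv}-\sum_{v\in S}\kappa_{v,c}\Big).
\]
If $S=\{v\}$, the limit is $-2\kappa_{v,c}\neq0$. If $|S|\geq2$, every vertex of $S$ lies on an edge inside $S$. The first sum is then at least $\sum_{v\in S}a_v$, and the limit is positive by (\ref{charges}). Both cases contradict $|\nabla\Phi_{\delta_k}(x^k)|\to0$.
\end{proof}

\begin{lemma}\label{index}
If $\delta$ is small enough, then at every critical point of $\Phi_\delta$ the Hessian is positive definite on a subspace of dimension $n$.
\end{lemma}

\begin{proof}
Suppose that this fails at critical points $z^k$ of $\Phi_{\delta_k}$, where $\delta_k\to0$. By Lemma~\ref{ends} we may assume that $z^k\to z^0\in M$. Call an edge $uv$ \emph{short} if $z^0_u=z^0_v$. Let $I$ be the set of vertices on no short edge. The short edges divide $V\setminus I$ into connected \emph{clusters}, each with at least two vertices. Split (\ref{chart}) as
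\[
 \Phi_\delta=\Psi_\delta+\sum_{uv\ \mathrm{short}}a_{uv}\log A_{uv},\qquad
 A_{uv}=|z_u-z_v|^2+\delta R_{uv},
\]
where $R_{uv}=r(z_u)r(z_v)$. Near $z^0$ each $R_{uv}$ is smooth and positive, and $\Psi_\delta(z)$ is smooth in $(z,\delta)$ near $(z^0,0)$.

\emph{Short edges are much shorter than $\sqrt{\delta_k}$.}
Let $\xi$ be the vector field with components $z_v-z^0_v$. It tends to zero at $z^k$, so $\xi\Psi_{\delta_k}\to0$ and $\delta_k(\xi R_{uv})/A_{uv}\to0$. For a short edge, $\xi|z_u-z_v|^2=2|z_u-z_v|^2$. Since $z^k$ is critical, we get
\[
 \sum_{uv\ \mathrm{short}}a_{uv}\frac{2|z^k_u-z^k_v|^2}{|z^k_u-z^k_v|^2+\delta_kR_{uv}(z^k)}\longrightarrow0 .
\]
All terms are non-negative, so $|z^k_u-z^k_v|=o(\sqrt{\delta_k})$ for every short edge.

\emph{Directions inside the clusters.}
Let primes denote derivatives at $z^k$ in the direction of a unit vector $\zeta\in\C^V$. For a short edge we have, uniformly in $\zeta$,
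\[
 A_{uv}=\delta_k(R_{uv}(z^0)+o(1)),\quad A_{uv}'=o(\sqrt{\delta_k}),\quad A_{uv}''=2|\zeta_u-\zeta_v|^2+O(\delta_k).
\]
Therefore
\begin{equation}\label{stiff}
 \delta_k\sum_{uv\ \mathrm{short}}a_{uv}(\log A_{uv})''\longrightarrow
 \sum_{uv\ \mathrm{short}}\frac{2a_{uv}}{R_{uv}(z^0)}|\zeta_u-\zeta_v|^2 .
\end{equation}
Choose one vertex in each cluster, and let $P_2\subseteq\C^V$ consist of the vectors that vanish on $I$ and on the chosen vertices. Clusters are connected, so the limit in (\ref{stiff}) is positive definite on $P_2$. A cluster with $s$ vertices contributes $2(s-1)\geq s$ real dimensions, so $\dim_\R P_2\geq n-|I|$.

\emph{Directions for the other vertices.}
Let $H$ be the Hessian of $\Psi_0$ at $z^0$, as a real quadratic form. Near $z^0$, the function $\Psi_0$ is the real part of a holomorphic function plus $\sum_v\gamma_v\log(1+|z_v|^2)$. By (\ref{charges}),
\[
 H(\zeta)+H(i\zeta)=\sum_v\frac{4\gamma_v|\zeta_v|^2}{(1+|z^0_v|^2)^2}>0\qquad\textrm{for }\zeta\neq0 .
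\]
So a real subspace $Y\subseteq\C^I$ on which $H\leq0$ satisfies $Y\cap iY=0$, and has dimension at most $|I|$. Hence $H$ is positive definite on a real subspace $P_1\subseteq\C^I$ of dimension at least $|I|$.

The terms $\log A_{uv}$ of the short edges do not involve the variables in $I$. Thus there are positive constants $C_1,C_2,C_3$ such that, for large $k$, the Hessian of $\Phi_{\delta_k}$ at $z^k$ takes on $\zeta_1+\zeta_2\in P_1\oplus P_2$ a value of at least
\[
 C_1|\zeta_1|^2-C_3|\zeta_1||\zeta_2|+(C_2/\delta_k-C_3)|\zeta_2|^2 .
\]
For large $k$ this is positive definite, and $\dim_\R(P_1\oplus P_2)\geq n$. This contradicts the choice of $z^k$.
\end{proof}

From now on we fix $\delta$ as in Lemma~\ref{index} and write $\Phi=\Phi_\delta$. It remains to relate the sets $\{\Phi\geq T\}$ to colorings. Choose $\theta>0$ so small that the \emph{caps} $\{x\in S^2:|x-c|<\theta\}$ have disjoint closures and a connected complement. For $x\in M$ put
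\[ w_{v,c}=\max\Big(0,\ \log\frac{\theta}{|x_v-c|}\Big). \]
For each $v$, at most one of the numbers $w_{v,c}$ is positive.

\begin{lemma}\label{asymptotics}
Uniformly on $M$,
\[
 \tfrac12\Phi=\sum_{v,c}\kappa_{v,c}w_{v,c}-\sum_{uv\in E(G)}a_{uv}\sum_c\min(w_{u,c},w_{v,c})+O(1).
\]
\end{lemma}

\begin{proof}
We have $\log|x_v-c|=-w_{v,c}+O(1)$. It remains to show that $A=|x_u-x_v|^2+\delta\rho(x_u)\rho(x_v)$ satisfies $\log A=-2\sum_c\min(w_{u,c},w_{v,c})+O(1)$.

The pairs $(x_u,x_v)\in S^2\times S^2$ that do not lie in a common cap form a compact set. On it, $A$ is continuous and positive, and all the minima vanish. Now let both points lie in the cap of $c$, with $s=|x_u-c|\geq t=|x_v-c|$. The sum of the minima is $\log(\theta/s)$, and $A=O(s^2)$. If $t\leq s/2$, then $|x_u-x_v|\geq s/2$. If $t>s/2$, then $\rho(x_u)\rho(x_v)$ is at least a positive constant times $s^2$. So $\log A=2\log s+O(1)$ in both cases.
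\end{proof}

\begin{theorem}\label{listTheorem}
Let $G$ be a graph on $n\geq1$ vertices with lists $L(v)\subseteq[q]$. If there are positive numbers $a_v$ satisfying (\ref{hyp}), then $X(G,L)$ is $(n-2)$--connected.
\end{theorem}

\begin{proof}
Write $X=X(G,L)$ and $M_T=\{\Phi\geq T\}$. The lists are non-empty, and so is $X$. By Lemmas~\ref{morse}, \ref{ends} and~\ref{index}, the pair $(M,M_T)$ is $(n-1)$--connected for large $T$. We show that $X$ is a homotopy retract of $M_T$, by a map $X\to M_T$ that is null-homotopic in $M$.

For $c\in L(v)$ define a continuous function on $M$ by
\[ m_{v,c}=\max\Big(0,\ w_{v,c}-\max_{u\in N(v)}w_{u,c}\Big), \]
where an empty maximum is $0$. At every point of $M$ the pairs $(v,c)$ with $m_{v,c}>0$ form a face of $X$. We have
\[ w_{v,c}\leq m_{v,c}+\sum_{u\in N(v)}\min(w_{u,c},w_{v,c}). \]
Multiply by $a_v$ and sum over all $v$ and $c\in L(v)$. Since $\kappa_{v,c}<a_v$, and $\kappa_{v,c}<0$ for $c\notin L(v)$, Lemma~\ref{asymptotics} gives
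\[ \tfrac12\Phi\leq\sum_v\sum_{c\in L(v)}a_vm_{v,c}+O(1). \]
Fix $T$ so large that in addition the $m_{v,c}$ have no common zero on $M_T$. Dividing them by their sum defines a continuous map $\mu:M_T\to X$.

For the other direction, choose a point $o\in\Sigma$ outside the caps. For each color choose a path $\pi_c:[0,\infty)\to\Sigma$ that starts at $o$, avoids the caps of the other colors, and converges to $c$. For $R\geq0$ and a point $t=(t_{v,c})\in X$, define $\iota_R(t)\in M$ by placing $v$ at $\pi_c(Rt_{v,c})$ if $t_{v,c}>0$, and at $o$ if there is no such $c$. This is continuous in $(R,t)$, and $\iota_0$ is constant.

At $\iota_R(t)$ we have $w_{v,c}>0$ only if $t_{v,c}>0$. So all the minima in Lemma~\ref{asymptotics} vanish, and only positive charges contribute. Some $t_{v,c}$ is at least $1/n$, and hence $\Phi\circ\iota_R\to\infty$ uniformly on $X$ as $R\to\infty$. Fix $R$ with $\iota_R(X)\subseteq M_T$. The map $\mu\circ\iota_R$ sends every face of $X$ into itself, so it is homotopic to the identity.

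Now let $g:S^j\to X$ be a map with $0\leq j\leq n-2$. Then $\iota_R\circ g$ is null-homotopic in $M$. As $(M,M_T)$ is $(n-1)$--connected, it is null-homotopic in $M_T$. Therefore $g\simeq\mu\circ\iota_R\circ g$ is null-homotopic in $X$.
\end{proof}

\begin{corollary}\label{connCor}
If $|L(v)|>\lambda(G)$ for every vertex $v$, then $X(G,L)$ is $(|V(G)|-2)$--connected. In particular this holds for $\Ind(G\square K_q)$ if $q>\lambda(G)$.
\end{corollary}

\begin{proof}
Lemma~\ref{weights} provides numbers $a_v$ satisfying (\ref{hyp}).
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{mainTheorem}
Let $q$ be a prime power and $d\geq1$. Every graph $G$ on $(d+1)(q-1)+1$ vertices with $\lambda(G)<q$ is a $(d,q)$--Tverberg graph.
\end{theorem}

\begin{proof}
Combine Corollary~\ref{connCor} with Theorem~\ref{criterion}.
\end{proof}

\begin{corollary}\label{mainCorollary}
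Let $q$ be a prime power, $d\geq1$, and $G$ a graph on $(d+1)(q-1)+1$ vertices. If $\deg u+\deg v<q$ for every edge $uv$, and in particular if $2D<q$, then $G$ is a $(d,q)$--Tverberg graph.
\end{corollary}

\begin{proof}
By Lemma~\ref{weights} we have $\lambda(G)<q$.
\end{proof}

Under these hypotheses $D<q$, so unused vertices can be added to the faces greedily. The Tverberg partition can thus be taken to be a proper $q$--coloring of all of $G$.

To see that the bounds are optimal we use Sierksma's point configuration. The cases $K_{1,2}$ and $K_{2,2}$ below were observed by Hell \cite{H}.

\begin{proposition}\label{sharp}
Let $d\geq1$ and $q=s+t$ with $s,t\geq1$. A graph on $(d+1)(q-1)+1$ vertices that contains $K_{s,t}$ is not an affine $(d,q)$--Tverberg graph.
\end{proposition}

\begin{proof}
Send one vertex $v$ to the barycenter $o$ of a $d$--simplex in $\R^d$, and send a group of $q-1$ vertices to each corner. Do this so that the two sides of $K_{s,t}$ lie in two different groups. Let $y$ be the common point of a Tverberg partition. If $y\neq o$, then every face contains a vertex from the group at a corner where $y$ has its largest barycentric coordinate. This is impossible with $q$ faces, so $y=o$.

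At least $q-1$ faces avoid $v$, and each of them meets every group. So there are exactly $q-1$ such faces, and each has one vertex from every group. Among them, $s$ meet one side of $K_{s,t}$ and $t$ meet the other. As $s+t>q-1$, some face contains an edge.
\end{proof}

The graph $K_{s,t}$ has $\lambda=s+t$, all its degree sums equal $s+t$, and for $s=\lfloor q/2\rfloor$ its maximal degree is $\lceil q/2\rceil$. So for a prime power $q$ and any $d\geq1$, all graphs on $(d+1)(q-1)+1$ vertices with degrees at most $D$ are Tverberg graphs if and only if $2D<q$.

Engstr\"om and Nor\'en \cite{EN} proved that $\Ind(G\square K_q)$ is shellable under Engstr\"om's condition. Our proof gives no shelling.

\begin{question}
Is $\Ind(G\square K_q)$ shellable whenever $\lambda(G)<q$?
\end{question}

\section{The affine version}\label{affineSection}

Now $q\geq2$ is any integer. The way to pass from a prime power to its multiples, by working over the fixed sphere of a group that permutes the colors, is due to Blagojevi\'c and Blagojevi\'c \cite{BB1,BB2}. We include a short proof of what we need. The new ingredient is Corollary~\ref{connCor}.

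\begin{theorem}\label{affineTheorem}
Let $q\geq2$ and $d\geq1$. Every graph $G$ on $(d+1)(q-1)+1$ vertices with $\lambda(G)<b(q)$ is an affine $(d,q)$--Tverberg graph. In particular this holds if $2D<b(q)$.
\end{theorem}

\begin{proof}
Let $N=(d+1)(q-1)$ and $X=\Ind(G\square K_q)$, and let $p_v\in\R^d$ be the image of the vertex $v$. Let $W\subset\R^q$ be the space of vectors with coordinate sum zero, and $e_c$ the orthogonal projection of the $c$-th unit vector to $W$. Following Sarkaria \cite{S}, let $U=\R^{d+1}\otimes W$ and let $F:X\to U$ be affine on faces with $F(v,c)=(p_v,1)\otimes e_c$. At a zero $t$ of $F$ the vector $\sum_vt_{v,c}(p_v,1)$ does not depend on $c$, and this gives a Tverberg partition into independent sets. So suppose that $|F|>\varepsilon>0$ on $X$.

Let $\Gamma$ be the elementary abelian $p$--group of order $b(q)$, acting freely on $[q]$. Then $F$ is $\Gamma$--equivariant. Write $U=U_0\oplus U_1$, where $U_0$ is the fixed subspace, and let $N_i=\dim U_i$, so that $N_0+N_1=N$. Let $B$ and $S$ be the unit ball and the unit sphere of $U_0$; the sphere is empty if $U_0=0$. Triangulate the pair $(B,S)$ so finely that $|\langle y-y',F(t)\rangle|\leq\varepsilon$ for all $t\in X$ and all $y,y'$ in a common simplex of $S$. For a simplex $\tau$ of $S$ put
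\[ L_\tau(v)=\{c:\ \langle y,F(v,c)\rangle\geq0\textrm{ for some }y\in\tau\},\qquad X_\tau=X(G,L_\tau). \]
For the other simplices of $B$ put $X_\tau=X$.

For $y\in S$ the numbers $\langle y,F(v,c)\rangle$ are constant on $\Gamma$--orbits of colors, and their sum over $c$ is zero. Hence each $L_\tau(v)$ is a non-empty union of orbits. By Corollary~\ref{connCor}, all $X_\tau$ are $(N-1)$--connected. They are also $\Gamma$--invariant, and $X_{\tau'}\subseteq X_\tau$ for $\tau'\subseteq\tau$.

Let $E$ be the join of $N_1+1$ copies of $\Gamma$. It is a free $\Gamma$--complex of dimension $N_1$, and it is $(N_1-1)$--connected. Since $E\times B$ is free and has dimension $N$, we can construct, one orbit of cells at a time, an equivariant map $g:E\times B\to X$ with $g(E\times\tau)\subseteq X_\tau$ for all $\tau$. Put $h=F\circ g$. For $y\in S$ we have $\langle y,h(e,y)\rangle\geq-\varepsilon$ and $|h(e,y)|>\varepsilon$, so $h(e,y)$ is not a negative multiple of $y$. The linear homotopy from $h$ to $h_0(e,y)=y$ therefore has no zero on $E\times S$.

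View $h$ and $h_0$ as sections of the vector bundle with fiber $U$ over $(E/\Gamma)\times B$, which is orientable over $\mathbb{F}_p$. By the homotopy, they have the same Euler class relative to $(E/\Gamma)\times S$, with coefficients in $\mathbb{F}_p$. For $h$ this class vanishes, as $h$ has no zero. For $h_0$ it is the cross product of $e(U_1)\in H^{N_1}(E/\Gamma)$ with a generator of $H^{N_0}(B,S)$.

But $U_1$ is a sum of non-trivial irreducible representations, and the Euler class of each is a non-zero linear form in the polynomial subring of the group cohomology $H^*(\Gamma;\mathbb{F}_p)$. Their product is non-zero, and $H^{N_1}(\Gamma;\mathbb{F}_p)$ injects into $H^{N_1}(E/\Gamma)$ because $E$ is $(N_1-1)$--connected. So $e(U_1)\neq0$, a contradiction.
\end{proof}

Next we show that $b(q)$ cannot be replaced by $q$. The reason is that a complete bipartite graph can force an affine map to compute the function $\max(\cdot,0)$, and hence to imitate a continuous map. We use the counterexamples to the topological Tverberg conjecture \cite{MW,F,BFZ}: if $q$ is not a prime power, then for some $d_0$ there is a continuous map from the $(d_0+1)(q-1)$--simplex to $\R^{d_0}$ without a Tverberg partition into $q$ faces.

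\begin{theorem}\label{counterexample}
Suppose that $q\geq2$ is not a prime power, and let $s=\lfloor(q-1)/2\rfloor$ and $t=\lceil(q-1)/2\rceil$. For some $d$ there is a disjoint union of copies of $K_{s,t}$ and isolated vertices, with $(d+1)(q-1)+1$ vertices in total, that is not an affine $(d,q)$--Tverberg graph.
\end{theorem}

\begin{proof}
Let $f:\sigma\to\R^{d_0}$ be a counterexample as above, where $\sigma$ is the standard simplex in $\R^{V_0}$ and $|V_0|=(d_0+1)(q-1)+1$. By compactness, all maps uniformly close to $f$ are counterexamples too.

If we bisect a longest edge of a triangulation, all new edges are at most $\sqrt3/2$ times as long as that edge. Repeating this produces arbitrarily fine triangulations of $\sigma$. So we may assume that $f$ is affine on the simplices of a triangulation obtained from $\sigma$ by $k$ edge bisections.

For a vertex $u$ of any of the intermediate triangulations, let $\beta_u$ be its barycentric coordinate, extended homogeneously to $\R^{V_0}_{\geq0}$. If $\beta_u(x)>0$, then the support of $x$ contains the support of $u$. If the $j$-th step bisects $uv$, put $\ell_j=\beta_u-\beta_v$ and $h_j=\max(\ell_j,0)$. Then
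\begin{quote}
$(*)$\quad among any vectors in $\R^{V_0}_{\geq0}$ with pairwise disjoint supports, at most two have $\ell_j\neq0$.
\end{quote}
After the bisection, the coordinates of $u$, of $v$ and of the midpoint are $h_j$, $h_j-\ell_j$ and $2(\beta_u-h_j)$, and the others are unchanged. By induction there are linear forms $\Lambda_j$ and a linear map $\Lambda$ to $\R^{d_0}$ with
\[
 \ell_j(x)=\Lambda_j\big(x,h_1(x),\ldots,h_{j-1}(x)\big),\qquad
 f(x)=\Lambda\big(x,h_1(x),\ldots,h_k(x)\big),
\]
the first for $x\in\R^{V_0}_{\geq0}$ and the second for $x\in\sigma$.

Let $G$ consist of the isolated vertices $V_0$, a set $O$ of $q-1$ further isolated vertices, and $k$ copies of $K_{s,t}$ with sides $A_j$ and $B_j$. It has $(d+1)(q-1)+1$ vertices for $d=d_0+k+1$. For a point of the simplex on $V(G)$, let $x$ be the vector of its coordinates in $V_0$, and $|x|$ their sum. Let $y_j$ and $\bar y_j$ be the sums of its coordinates in $A_j$ and in $B_j$. Consider the affine map to $\R^d$ with components
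\[
 |x|,\qquad \Lambda(x,y_1,\ldots,y_k),\qquad
 \Lambda_j(x,y_1,\ldots,y_{j-1})-y_j+\bar y_j\quad(1\leq j\leq k).
\]

Suppose that $q$ points with pairwise disjoint independent supports have the same image. We claim that each of them satisfies $y_j=h_j(x)$ and $\bar y_j=h_j(x)-\ell_j(x)$ for all $j$. Assume this for the indices below $j$. Then $\ell_j(x)-y_j+\bar y_j$ has the same value $\alpha$ at all $q$ points. If $\alpha>0$, then by $(*)$ at least $q-2$ of the points have $\bar y_j>0$. This is impossible, since $q\geq6$ implies $|A_j|,|B_j|\leq q-3$. In the same way $\alpha<0$ is impossible. So $y_j-\bar y_j=\ell_j(x)$. Independence gives $y_j\bar y_j=0$, and the claim follows.

If the common value of $|x|$ is positive, then the $q$ points $x/|x|$ lie in disjoint faces of $\sigma$ and have the same image under $f$, contrary to the choice of $f$. If it is zero, then all $x$, $y_j$ and $\bar y_j$ vanish. Then the $q$ disjoint supports lie in $O$, which has only $q-1$ elements. So no such points exist.
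\end{proof}

\begin{corollary}\label{characterization}
An integer $q\geq2$ is a prime power if and only if, for all $d\geq1$, every graph on $(d+1)(q-1)+1$ vertices with $\deg u+\deg v<q$ on all edges is an affine $(d,q)$--Tverberg graph.
\end{corollary}

\begin{proof}
Use Corollary~\ref{mainCorollary} and Theorem~\ref{counterexample}, where all degree sums equal $q-1$.
\end{proof}

For odd $q$ the graph of Theorem~\ref{counterexample} has $2D=q-1$, so the condition $2D<q$ fails as well when $q$ is odd and not a prime power. Since $K_{s,t}\subseteq K_{q-1}$, the theorem also shows that the optimal colored Tverberg theorem \cite{BMZ} fails for affine maps whenever $q$ is not a prime power.

We have not determined the exact affine threshold for such $q$. The first open case of the following question is $q=6$ and $D=2$.

\begin{question}
If $2D\geq b(q)$, is there for some $d$ a graph with degrees at most $D$ that is not an affine $(d,q)$--Tverberg graph?
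\end{question}

\section{Strong colorings}\label{strongSection}

Add isolated vertices to $G$ until its order is divisible by $q$. The graph is \emph{strongly $q$--colorable} if, for every partition of the vertices into blocks of size $q$, there is a proper $q$--coloring that uses all colors on each block. The least such $q$ is the \emph{strong chromatic number}, introduced by Alon and Fellows; see \cite{A,Fe}. It is at least $2D$ for $K_{D,D}$, and a well-known conjecture says that it never exceeds $2D$. Haxell proved the upper bounds $3D-1$ \cite{Ha1} and $(11/4+o(1))D$ \cite{Ha2}. The bound $(2+o(1))D$ was known when $D$ is linear in the number of vertices \cite{LS}.

\begin{theorem}\label{strong}
If $q$ is a prime power and $\lambda(G)<q$, then $G$ is strongly $q$--colorable. Hence the strong chromatic number of a graph of maximal degree $D$ is at most the least prime power greater than $2D$, which is $2D+O(D^{0.525})$.
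\end{theorem}

\begin{proof}
Let $B_1,\ldots,B_m$ be the blocks, and choose $u_i\in B_i$. Add the following isolated vertices, which does not change $\lambda(G)$: one vertex $v$, a set $C_i$ of $q-2$ vertices for each $i$, and a set $O$ of $q-1$ vertices. The total is $(2m+1)(q-1)+1$. Consider the $2m$ sets $B_i$ and $C_i\cup\{u_i,v\}$, all of size $q$. Summing barycentric coordinates over each of them defines an affine map to $\R^{2m}$.

By Theorem~\ref{mainTheorem} there are $q$ points with disjoint independent supports and the same image. Take one of the $2m$ sets. If the corresponding coordinate of the image is zero, no support meets the set. If it is positive, every support meets the set, so each meets it exactly once and together they cover it. Two sets that share a vertex are therefore of the same kind, and the sets form a connected hypergraph. Some support avoids $O$, so all the sets are of the second kind. The supports thus give the required coloring.

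The last statement follows from Lemma~\ref{weights} and the bound on prime gaps in \cite{BHP}.
\end{proof}

When $2D+1$ is a prime power, this bound exceeds the conjectured one by $1$. The exact conjecture remains open.

\end{document}
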